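# Learning random symbolic determinants in polynomial time

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $f=\det(x_1A_1+\dots+x_mA_m)$, where the $A_i$ are unknown random $n\times n$ matrices. We recover the matrices, up to the symmetries of the determinant, from black-box access to $f$ in time polynomial in $n$ and $m$. This holds for every $m\ge5$, over $\mathbb Q$ and over finite fields of every characteristic. Previous polynomial-time algorithms for random matrices required $m\ge n^2$.

Murthy, Nair and Saha test polynomial equivalence by using the Lie algebra of a polynomial to expose a hidden matrix algebra. A projection to few variables destroys this Lie algebra. We show how to restore it: the singular points of one five-variable restriction of $f$ determine, efficiently, the whole $n^2$-variable determinant. The same method learns random symmetric determinants for every $m\ge4$.

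## 1. Introduction

The problem is to find, given black-box access to

$$f(x)=\det(x_1A_1+\dots+x_mA_m),\qquad A_i\in M_n(k),$$

matrices $B_i$ of the same size with $f=\det(\sum x_iB_i)$. After homogenization, this includes determinants of matrices of affine forms in $m-1$ variables.

This is the determinant case of Kayal's *affine projection problem* [Kay12]. The general projection problem is NP-hard [Kay12], and symbolic determinants simulate algebraic branching programs. It is therefore natural to ask about random $A_i$. Aaronson and Drucker [AD08] proposed determinants of random linear forms as candidate pseudorandom polynomials.

### Previous results

* **At least $n^2$ variables.** If the $n^2$ entries of $\sum x_iA_i$ are linearly independent, the problem reduces to determinant equivalence testing. Kayal [Kay12] solved this over $\mathbb C$, and Kayal, Nair and Saha [KNS19] solved it over extensions of finite fields. Garg, Gupta, Kayal and Saha [GGKS19] solved it over finite fields, under mild restrictions, and over $\mathbb Q$ with output in a small extension. They reduced it to *full matrix algebra isomorphism* (FMAI): given an algebra isomorphic to $M_n(k)$, find an isomorphism. Murthy, Nair and Saha [MNS20] proved that FMAI, determinant equivalence testing and trace-IMM equivalence testing are randomized polynomial-time equivalent.
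* **Rank-one matrices.** Aravind et al. [A+26] learn $\det(A_0+\sum x_iA_i)$ in the worst case when every $A_i$ with $i\ge1$ has rank one. That class does not contain random tuples.
* **Identifiability.** Reichstein and Vistoli [RV17] showed that for $m\ge4$ a general determinantal form has finitely many inequivalent representations. Brassil and Reichstein [BR20] treat symmetric representations. These results give no efficient algorithm.
* **Symmetric matrices.** Algorithms are known for plane curves, that is, $m=3$ [PSV12]. For more variables, Dey [Dey17] proposes a heuristic.

To our knowledge, no polynomial-time algorithm was known for random tuples with $5\le m<n^2$.

### Results

Throughout, $k$ is $\mathbb Q$ or $\mathbb F_q$. Over $\mathbb F_q$, put $b=\log q$. Over $\mathbb Q$, let $b$ bound the bit length of the coefficients of $f$ and of a common denominator. If $q\le n$, we make the usual assumption that the black box accepts points over an extension field of size $\mathrm{poly}(n)$.

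Section 3 defines a Zariski-open condition on tuples, called *nondegeneracy*.

**Theorem 1.** Let $n\ge2$ and $m\ge5$.

**(a)** Suppose the entries of $A_1,\dots,A_m$ are independent, and each takes any given value with probability at most $1/s$. Then the tuple is nondegenerate with probability at least
$$1-400\,n^6s^{-\lfloor m/5\rfloor}.$$

**(b)** There is a randomized $\mathrm{poly}(n,m,b)$-time algorithm with the following guarantee. For every nondegenerate tuple, given $n$ and black-box access to $f$, it outputs with probability at least $2/3$ matrices $B_i$ such that $f=\det(\sum x_iB_i)$. Moreover, for some invertible $P,Q$,
$$B_i=PA_iQ\ \text{ for all } i,\qquad\text{or}\qquad B_i=PA_i^{T}Q\ \text{ for all } i.$$
Over $\mathbb F_q$, the $B_i$ have entries in $\mathbb F_q$. Over $\mathbb Q$, they have entries in a number field of degree at most $n$, and the algorithm also outputs a polynomial-size circuit for $f$ over $\mathbb Q$.

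**(c)** Over $\mathbb Q$, finding a *rational* representation for every nondegenerate input is randomized polynomial-time equivalent to FMAI. This holds already for $m=5$.

For example, uniformly random matrices over a field of size much larger than $n^6$ are learned for every $m\ge5$. Random $0/1$ matrices, even over $\mathbb F_2$, are learned once $m\ge C\log n$ for an absolute constant $C$. The entries need not be identically distributed, so random perturbations of an arbitrary tuple are covered too.

In these ranges the secret key of the Aaronson–Drucker candidate can be recovered. Merely distinguishing a determinant from a random form is easier, because its singular locus has codimension at most four [vzG87]. The new point is recovery.

**Theorem 2.** Let $\operatorname{char}k\ne2$, $n\ge 2$ and $m\ge4$. Let the $A_i$ be symmetric, with upper-triangular entries distributed as in Theorem 1(a). There is a randomized polynomial-time algorithm that, except on a set of tuples of probability at most $128\,n^5s^{-\lfloor m/4\rfloor}$, outputs with probability at least $2/3$ matrices $B_i=\gamma P^TA_iP$. Here $\gamma\neq0$ and the invertible matrix $P$ are defined over an extension of $k$ of polynomial degree.

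Both theorems follow from a general reduction of projection problems to equivalence problems, Theorem 8.

### The idea

The method of [MNS20], which builds on [Kay12, GGKS19], computes the Lie algebra of the input polynomial, decomposes it, and reduces what remains to splitting a matrix algebra. It needs an invertible substitution, since a projection need not have any continuous symmetries.

We first undo the projection. Restrict $f$ to five variables, obtaining $\varphi(y)=\det\Lambda(y)$. This hypersurface in $\mathbb P^4$ has finitely many singular points, and we prove two facts about them.

1. The forms of degree $n-1$ vanishing at these points are exactly the forms $\operatorname{tr}(C\operatorname{adj}\Lambda(y))$ with $C\in M_n$. They give a computable copy of $M_n$, in an unknown basis.
2. No nonzero form of degree $n-2$ vanishes at all of them.

The singular points persist in the family $\det(\Lambda(y)+tC)$. By the second fact, persistence forces all terms of order at least two in $t$ once the first-order term is known. The last term is $t^n\det C$. We can therefore evaluate the full determinant on our copy of $M_n$, and the Lie algebra method applies.

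The codimension-four singular locus has been used for lower bounds [vzG87, ABV17]. Studying extensions of a variety through deformations of its cone is classical [Pin74]. Our contribution is to turn this geometry into a reconstruction algorithm.

## 2. Tools

Let $K$ be an algebraic closure of $k$. Write $D_u$ for the derivative in direction $u$. Besides textbook commutative algebra and the Skolem–Noether theorem, we use the following facts.

**(F1)** Over any field, the ideal of $(n-1)$-minors of a generic $n\times n$ matrix is prime and Cohen–Macaulay of codimension $4$ [HE71]. The same holds with codimension $3$ for a generic symmetric matrix [Kut74]. It holds with codimension $6$ for the $(2n-2)$-Pfaffians of a generic alternating $2n\times2n$ matrix [KL80].

**(F2)** Define the degree of a closed affine set as the sum of the degrees of its irreducible components. Then $\deg(X\cap Y)\le\deg X\deg Y$. The closure of a linear projection of $X$ has degree at most $\deg X$. The set $X$ is cut out by polynomials of degree at most $\deg X$ [Hei83].

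**(F3)** Fix $c$. Given polynomials in $c$ variables with finitely many common zeros, one can compute a basis of the quotient algebra, its multiplication table, and the classes of the variables. The time is polynomial in the dense input size, including bit complexity over $\mathbb Q$ [HL11].

**(F4)** FMAI over finite fields is solvable in randomized polynomial time [Rón90]. So is univariate factorization over $\mathbb Q$ and over finite fields.

**(F5)** (Schwartz–Zippel.) Suppose independent random variables each take any given value with probability at most $1/s$. Then a nonzero polynomial of degree $\Delta$ vanishes on them with probability at most $\Delta/s$.

## 3. Good sections

Let $G\in k[z_1,\dots,z_N]$ be a form of degree $d\ge2$, and put
$$I=(G,\partial_1G,\dots,\partial_NG)\subset K[z].$$
Call $G$ **admissible of codimension $c$** if its $N$ partial derivatives are linearly independent, $I$ is radical, and $K[z]/I$ is Cohen–Macaulay of dimension $N-c$. In particular, $V(I)$ then has pure codimension $c$.

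By (F1), the determinant is admissible with $c=4$ and the Pfaffian with $c=6$. In characteristic other than two, the symmetric determinant is admissible with $c=3$. In each case $G$ lies in the ideal of its partials by row expansion. The partials are independent because inversion permutes the invertible matrices of the given type.

A *section* is a linear map $\Lambda:K^{c+1}\to K^N$, with columns $u_0,\dots,u_c$. Put $\varphi(y)=G(\Lambda y)$. Let $\Sigma\subset\mathbb P^c(K)$ be the set where $\varphi$ and all its partials vanish.

**Definition.** The section $\Lambda$ is **good** if every $p\in\Sigma$ satisfies the following conditions:

* (i) $p_0\ne0$, so that we may normalize $p_0=1$;
* (ii) the matrix $H(p)=(\partial_i\partial_j\varphi(p))_{1\le i,j\le c}$ is invertible;
* (iii) $\Lambda p\in V(I)$.

A linear map $A:k^m\to k^N$, with columns $A_1,\dots,A_m$, is **nondegenerate** if $AR$ is good for some $R\in K^{m\times(c+1)}$.

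Condition (i) implies that $\Sigma$ is finite. For the determinant, (ii) and (iii) say that each singular point is an ordinary double point at which the matrix has corank at least two.

**Lemma 3.** On $K^N\times(K^N)^c$, consider the functions $F_i(z,u)=D_{u_i}G(z)$ for $1\le i\le c$. Take a point at which $z\in V(I)$ and $(D_{u_i}D_{u_j}G(z))_{i,j}$ is invertible. In the local ring at this point, $F_1,\dots,F_c$ generate the same ideal as $I$.

*Proof.* The $F_i$ lie in the ideal generated by $I$, and their differentials are independent. The quotient by the $F_i$ is therefore a regular local ring, hence a domain, of codimension $c$. It surjects onto the quotient by $I$, which has the same dimension. A proper quotient of a Noetherian local domain has smaller dimension, so the surjection is an isomorphism. ∎

**Lemma 4.** The sections that are not good form a proper closed subset $\mathcal B\subset K^{N(c+1)}$ of degree at most
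$$\Delta=(2d)^{c+1}(c+1+2cd).$$

*Proof.* Let $Z\subset K^{N(c+1)}\times\mathbb P^c$ be the closed set of pairs $(\Lambda,p)$ with $p\in\Sigma$. Let $Z_{\rm bad}\subset Z$ consist of the pairs violating (i), (ii) or (iii).

On the chart $p_0=1$, we may replace the coordinate $u_0$ by $z=\Lambda p$. By Euler's identity, $Z$ is then defined by
$$G(z)=F_1(z,u)=\dots=F_c(z,u)=0.$$

*Closedness.* Conditions (i) and (ii) are open. By Lemma 3, near a pair satisfying all three conditions, every pair in $Z$ satisfies (iii). Hence $Z_{\rm bad}$ is closed. Its projection $\mathcal B$ is closed because $\mathbb P^c$ is complete.

*Dimension.* Fix $p$ with $p_0=1$. The fibre of $Z$ over $p$ has two parts.

* Suppose $G(z)=0$ and $z\notin V(I)$. Then $\nabla G(z)\neq0$, so each of $u_1,\dots,u_c$ is confined to a hyperplane. This part has codimension at least $c+1$.
* The part with $z\in V(I)$ has codimension $c$. Since $I$ is radical, the Jacobian of its generators has rank $c$ at a general point of each component of $V(I)$. At such a point the Hessian of $G$ has rank $c$. A symmetric form is nondegenerate on a complement of its kernel, so (ii) holds for general $u$. Thus (ii) fails only in codimension at least $c+1$.

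So the fibres of $Z_{\rm bad}$ over this chart have codimension at least $c+1$. The same count in the other charts shows that every fibre of $Z$ has codimension at least $c$. The hyperplane $p_0=0$ has dimension $c-1$. Therefore $\dim Z_{\rm bad}<N(c+1)$.

*Degree.* In each standard chart, in the original coordinates, $Z$ is defined by $c+1$ equations of degree at most $2d$. The set $Z_{\rm bad}$ is the union of the following pieces:

* the part of $Z$ with $p_0=0$ in each of the charts $p_i=1$, for $1\le i\le c$;
* the components of $Z$ in the chart $p_0=1$ on which (iii) does not hold identically;
* the part of $Z$ in the chart $p_0=1$ on which $\det H=0$, an equation of degree at most $2cd$.

By (F2), these contribute at most $c(2d)^{c+1}$, $(2d)^{c+1}$ and $2cd(2d)^{c+1}$ to the degree of $\mathcal B$. ∎

**Lemma 5.**

1. Suppose the entries of $A$ are independent and each takes any given value with probability at most $1/s$. Then $A$ is nondegenerate with probability at least $1-\Delta s^{-\lfloor m/(c+1)\rfloor}$.
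2. If $A$ is nondegenerate and the entries of $R$ are independent and uniform in a finite set $\Gamma$, then $AR$ is good with probability at least $1-\Delta/|\Gamma|$.

*Proof.* (1) Put $r=\lfloor m/(c+1)\rfloor$, and choose $\alpha_1,\dots,\alpha_r\in K$ linearly independent over $k$. Consider the section with columns
$$u_j=\sum_{i=1}^r\alpha_iA_{jr+i},\qquad 0\le j\le c.$$
Its entries are independent, and each takes any given value with probability at most $s^{-r}$. Apply (F5) to a nonzero polynomial of degree at most $\Delta$ that vanishes on $\mathcal B$.

(2) Suppose $AR_0$ is good. By (F2), some polynomial $F$ of degree at most $\Delta$ vanishes on $\mathcal B$ but not at $AR_0$. Apply (F5) to $R\mapsto F(AR)$. ∎

For the determinant, $\Delta=(2n)^5(5+8n)\le400n^6$. This proves Theorem 1(a). For the symmetric determinant, $\Delta=(2n)^4(4+6n)\le128n^5$.

## 4. Undoing the projection

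For $C\in K^N$, define the form
$$g_C(y)=(D_CG)(\Lambda y).$$

**Lemma 6.** Let $\Lambda$ be good.

1. No nonzero form of degree $d-2$ vanishes on $\Sigma$.
2. The map $C\mapsto g_C$ is an isomorphism from $K^N$ onto the space of forms of degree $d-1$ vanishing on $\Sigma$.
3. Every section $\Lambda'$ with $G(\Lambda'y)=\varphi(y)$ is good.

*Proof.* At first assume only (i) and (ii). Let $S=K[y_0,\dots,y_c]$, and let $J\subset S$ be the ideal obtained from $I$ by substituting $z=\Lambda y$. By the chain rule, its projective zero set $\Sigma_\Lambda$ is contained in $\Sigma$. Hence $\dim S/J\le1$.

The graded ring $(K[z]/I)[y]$ is Cohen–Macaulay of dimension $N+1$. Its quotient by the $N$ linear forms $z-\Lambda y$ is $S/J$. These forms are therefore a regular sequence, and $S/J$ is Cohen–Macaulay of dimension one. The Hilbert series satisfy
$$(1-t)^{c+1}\,\mathrm{HS}_{S/J}(t)=(1-t)^N\,\mathrm{HS}_{K[z]/I}(t)=1-Nt^{d-1}+O(t^d).\tag{1}$$

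The ideal $J$ contains $\partial_1\varphi,\dots,\partial_c\varphi$. By (ii), these generate the maximal ideal at each point of $\Sigma_\Lambda$. A generically reduced Cohen–Macaulay ring is reduced, so $J$ is the full vanishing ideal of $\Sigma_\Lambda$.

If $\Lambda$ is good, then $\Sigma_\Lambda=\Sigma$. The generators of $J$ have degree at least $d-1$, which gives part 1. The $g_C$ span $J_{d-1}$, and (1) gives $\dim J_{d-1}=N$. This gives part 2.

For part 3, conditions (i) and (ii) depend only on $\varphi$. By (1), the finite sets $\Sigma_{\Lambda'}\subseteq\Sigma=\Sigma_\Lambda$ have the same Hilbert series, and hence the same cardinality. So they are equal, which is (iii). ∎

Now let $\Lambda$ be good and defined over $k$. From here on set $y_0=1$, and let $\nabla$ denote the gradient in $y_1,\dots,y_c$. Define
$$\mathcal O=k[y_1,\dots,y_c]/(\varphi,\nabla\varphi),$$
and let $\mathbf p\in\mathcal O^c$ be the class of $(y_1,\dots,y_c)$. By (ii), $\mathcal O\otimes K=K^\Sigma$. Evaluation at $\mathbf p$ is thus simultaneous evaluation at all the singular points. Put
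$$V=\{h\in k[y]:\deg h\le d-2\},\qquad W=\{g\in k[y]:\deg g\le d-1,\ g(\mathbf p)=0\}.$$

By Lemma 6, evaluation $V\to\mathcal O$ is injective. Choose a $k$-linear left inverse $\pi:\mathcal O\to V$. By (F3) and linear algebra, $\mathcal O$, $\mathbf p$, $W$ and $\pi$ can be computed from $\varphi$ in polynomial time, for fixed $c$.

Also by Lemma 6, $C\mapsto g_C$ is an isomorphism $k^N\to W$. Define a form $\widehat G$ on $W$ by
$$\widehat G(g_C)=G(C).$$
The algorithm does not know this isomorphism. It can nevertheless evaluate $\widehat G$.

**Proposition 7.** The form $\widehat G$ depends only on $\varphi$. For fixed $c$, its value at $g\in W$ can be computed from $\varphi$ and $g$ in deterministic polynomial time.

*Proof.* **The equations.** Take unknowns $v=(\eta,h)\in\mathcal O^c\times V$ and a parameter $t$. Put $\Phi=\varphi+tg+h$, and define
$$\Psi(t,v)=\Big((\nabla\Phi)(\mathbf p+\eta),\ \pi\big(\Phi(\mathbf p+\eta)\big)\Big)\in\mathcal O^c\times V.$$
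In coordinates, $\Psi$ is a polynomial map over $k$ of degree at most $d$, and $\Psi(0,0)=0$. Since $\nabla\varphi(\mathbf p)=0$ and $\pi(h(\mathbf p))=h$, its derivative with respect to $v$ at the origin is
$$L(\eta,h)=\big(H(\mathbf p)\eta+\nabla h(\mathbf p),\ h\big).$$
This map is invertible by (ii).

Put $\Theta(t,v)=v-L^{-1}\Psi(t,v)$. Every monomial of $\Theta$ is divisible by $t$ or has degree at least two in $v$. Consequently $\Psi=0$, equivalently $v=\Theta(t,v)$, has exactly one power series solution
$$v(t)=\sum_{j\ge1}v_jt^j,$$
both over $k$ and over $K$. Starting from $v=0$, each application of $\Theta$ gives one more correct coefficient.

**Identifying the solution.** Write $g=g_C$, and expand
$$\Phi^*=G(\Lambda y+tC)=\varphi+tg+h^*(t),\qquad h^*(t)=\sum_{j=2}^dt^jh_j.$$
Here $\deg h_j\le d-j$, so $h_j\in V$. Also $h_d=G(C)$.

For each $p\in\Sigma$, condition (ii) and Hensel's lemma give $\eta_p(t)\in tK[[t]]^c$ with
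$$(\nabla\Phi^*)(p+\eta_p(t))=0.$$
This says that $F_1,\dots,F_c$ vanish along the formal curve $z(t)=\Lambda(p+\eta_p(t))+tC$, with $u$ fixed. By (iii), $z(0)\in V(I)$. Lemma 3 now shows that every element of $I$ vanishes along the curve. In particular $G$ does, so
$$\Phi^*(p+\eta_p(t))=0.$$

Using $\mathcal O\otimes K=K^\Sigma$, assemble the $\eta_p$ into a single series $\eta^*$. Then $(\eta^*,h^*)$ solves $\Psi=0$, so it equals $v(t)$. Therefore **$\widehat G(g)$ is the coefficient of $t^d$ in the $V$-component of $v(t)$.** The system $\Psi$ was built from $\varphi$ and $g$ alone.

**Complexity.** Apply $\Theta$ a total of $d$ times, truncating modulo $t^{j+1}$ after step $j$. Each application is evaluated by arithmetic in $\mathcal O[t]/(t^{d+1})$, without expanding $\Theta$ into monomials. This takes polynomially many field operations.

Over $\mathbb Q$ we must also bound the size of the $v_j$. The map $\Theta$ is formed from products of $O(d)$ elements of $\mathcal O$ and from linear maps of polynomial bit size. Hence there are positive integers $\delta,\kappa$ of polynomial bit length with the following properties: $\delta\Theta$ has integer coefficients, and in each coordinate of $\Theta$ the absolute values of the coefficients sum to at most $\kappa$.

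By induction, $\delta^{2j-1}v_j$ is integral. Indeed, a monomial of degree $a$ in $t$ and degree $r$ in $v$ contributes to $v_j$ a term with denominator dividing $\delta^{1+2(j-a)-r}$, and $2a+r\ge2$.

For complex $|t|\le\kappa^{-2}$, the map $\Theta(t,\cdot)$ preserves the ball $\|v\|_\infty\le\kappa^{-1}$. Cauchy's estimate, applied to the untruncated iterates, gives $\|v_j\|_\infty\le\kappa^{2j}$. Thus $v_1,\dots,v_d$ have polynomial bit length, and so do all intermediate values. ∎

**Theorem 8 (projection reduces to equivalence).** Fix $c$, and suppose $|k|\ge10\Delta$. Let $G$ be admissible of codimension $c$ and degree $d$, and let $A$ be nondegenerate. Given only $d$ and black-box access to $f(x)=G(Ax)$, a randomized $\mathrm{poly}(m,d,b)$-time algorithm outputs

* a vector space $W$ and elements $g_1,\dots,g_m\in W$, and
* a polynomial-time evaluation procedure for a form $\widehat G$ on $W$.

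With probability at least $9/10$, some linear isomorphism $k^N\to W$ carries $G$ to $\widehat G$ and each $A_i$ to $g_i$. In particular, $f(x)=\widehat G(\sum x_ig_i)$.

*Proof.* Choose $R$ with entries from a set of size $10\Delta$. By Lemma 5, $\Lambda=AR$ is good with probability at least $9/10$. Compute
$$\varphi(y)=f(Ry),\qquad g_i(y)=(\partial_if)(Ry)$$
by dense interpolation in a constant number of variables. By the chain rule, $g_i=g_{A_i}$. Now apply Lemma 6 and Proposition 7. ∎

## 5. The restored Lie algebra

Let $G=\det$. It remains to test equivalence for $\widehat G$. We follow the route from Lie algebras to matrix algebras taken in [GGKS19, MNS20], with proofs that work in every characteristic.

For the analysis, identify $W$ with $M_n(k)$ and $\widehat G$ with $\det$. Let $\mathcal L,\mathcal R\subset\operatorname{End}(W)$ be the algebras of left and right multiplications. Their intersection is the scalars $k$. Define
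$$\mathfrak g=\{E\in\operatorname{End}(W):\ (D_{Ew}\widehat G)(w)=\lambda\widehat G(w)\text{ identically, for some }\lambda\in k\}.$$

Each point $w$ gives a linear equation on $(E,\lambda)$, whose coefficients are computable by interpolation. Suppose the equations collected so far admit a false solution. By (F5), a random point with coordinates in $\Gamma$ excludes it with probability at least $1-n/|\Gamma|$. So $n^4+1$ random points determine $\mathfrak g$, with error probability at most $n(n^4+1)/|\Gamma|$.

**Lemma 9.** $\mathfrak g=\mathcal L+\mathcal R$.

*Proof.* The inclusion $\supseteq$ follows from Jacobi's formula.

For the converse, write $E$ as a linear combination of the derivations $z_{rs}\partial_{ij}$. Grade polynomials by their degrees in each row and each column. The determinant is homogeneous for this grading. So every component of $E$ of nonzero weight annihilates it, and the component of weight zero multiplies it by $\lambda$. There are four kinds of component.

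* A single term $e\,z_{rs}\partial_{ij}$ with $r\neq i$ and $s\ne j$. This annihilates $\det$ only if $e=0$.
* A sum $\sum_je_jz_{rj}\partial_{ij}$ with $r\ne i$. This replaces row $i$ by $(e_jz_{rj})_j$. Laplace expansion along rows $i$ and $r$ gives the terms $\pm(e_j-e_l)z_{rj}z_{rl}$ times complementary minors. So all the $e_j$ are equal, and the component lies in $\mathcal L$.
* The analogous sum for columns, which lies in $\mathcal R$.
* A sum $\sum e_{ij}z_{ij}\partial_{ij}$. Here $\sum_ie_{i\sigma(i)}=\lambda$ for every permutation $\sigma$. Comparing permutations that differ by a transposition gives $e_{ij}+e_{rs}=e_{is}+e_{rj}$. Thus $e_{ij}=\alpha_i+\beta_j$, and the component lies in $\mathcal L+\mathcal R$. ∎

**Lemma 10.** The unordered pair $\{\mathcal L,\mathcal R\}$ can be computed from $\mathfrak g$ by linear algebra and one quadratic equation with roots in $k$.

*Proof.* Let bars denote quotients by the scalars. Then $\bar{\mathfrak g}=\bar{\mathcal L}\oplus\bar{\mathcal R}$. Since $\operatorname{End}(W)=\mathcal L\otimes\mathcal R$, we have $\operatorname{End}(W)/\mathfrak g=\bar{\mathcal L}\otimes\bar{\mathcal R}$.

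Composition induces a computable bilinear map $\mu:\bar{\mathfrak g}\times\bar{\mathfrak g}\to\operatorname{End}(W)/\mathfrak g$. For $X,X'\in\bar{\mathcal L}$ and $Y,Y'\in\bar{\mathcal R}$,
$$\mu(X+Y,X'+Y')=X\otimes Y'+X'\otimes Y.$$
Solve the following linear system in $\theta\in\operatorname{End}(\bar{\mathfrak g})$ and $\lambda\in k$:
$$\mu(\theta E,E')+\mu(E,\theta E')=\lambda\mu(E,E')\qquad\text{for all }E,E'\in\bar{\mathfrak g}.$$
Every $\theta$ that is scalar on each summand occurs in a solution. We show that no other $\theta$ does.

Take linearly independent $X,X'\in\bar{\mathcal L}$. The equation reads
$$X'\otimes(\theta X)_{\bar{\mathcal R}}+X\otimes(\theta X')_{\bar{\mathcal R}}=0.$$
Since $\dim\bar{\mathcal L}\ge3$, it follows that $\theta$ preserves $\bar{\mathcal L}$. Likewise it preserves $\bar{\mathcal R}$. The equation
$$\theta X\otimes Y+X\otimes\theta Y=\lambda X\otimes Y$$
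now shows that every nonzero vector in either summand is an eigenvector. Hence $\theta$ is scalar on each summand.

The two eigenspaces of any nonscalar solution are therefore $\bar{\mathcal L}$ and $\bar{\mathcal R}$. Take their preimages in $\mathfrak g$. ∎

## 6. Proof of Theorem 1(b) and (c)

### Large fields

Suppose first that $|k|\ge10^4n^6$, and take a sample set $\Gamma$ of that size. Apply Theorem 8 and Lemma 10, and let $\mathcal A$ be either of the two algebras found. After transposing all the $A_i$ if necessary, we may assume $\mathcal A=\mathcal L$.

Choose a random $w_0\in W$. With probability at least $1-n/|\Gamma|$ we have $\widehat G(w_0)\neq0$, so $w_0$ corresponds to an invertible matrix $C_0$. Solve for the unique $E_i\in\mathcal A$ with $E_iw_0=g_i$. This $E_i$ is left multiplication by $A_iC_0^{-1}$.

Suppose we have an algebra isomorphism $\rho:\mathcal A\otimes k'\to M_n(k')$, for some field $k'\supseteq k$. By Skolem–Noether, $\rho(E_i)=PA_iC_0^{-1}P^{-1}$ for a single invertible $P$. Then
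$$B_i=\operatorname{diag}(\widehat G(w_0),1,\dots,1)\,\rho(E_i)$$
is the required output.

Over a finite field, (F4) supplies $\rho$ with $k'=k$.

Over $\mathbb Q$ we use the standard splitting by an eigenvalue (compare [BR90]). By (F5) applied to the discriminant, a random $E\in\mathcal A$ has a squarefree minimal polynomial of degree $n$ with probability at least $1-n^2/|\Gamma|$. Factor this polynomial, and adjoin a root $\lambda$ of one irreducible factor to obtain $k'$. The left ideal
$$\{X\in\mathcal A\otimes k':XE=\lambda X\}$$
has dimension $n$. Left multiplication on it gives $\rho$.

For the circuit over $\mathbb Q$, note that the polynomials
$$\tfrac1n\operatorname{tr}_W\Big(\big(\textstyle\sum x_iE_i\big)^j\Big),\qquad 1\le j\le n,$$
are the power sums of the eigenvalues of $(\sum x_iA_i)C_0^{-1}$. Newton's identities then give a polynomial-size rational circuit for $f/\widehat G(w_0)$.

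The total error probability is less than $1/3$.

### Small finite fields

Run the algorithm over the smallest extension $k'=\mathbb F_{q^e}$ of size at least $10^4n^6$. If $q>n$, then $e\le15$. In that case a query over $k'$ can be simulated by interpolating $f$ on an $\mathbb F_q$-subspace of dimension at most $e$. If $q\le n$, such queries are available by assumption.

After a possible transposition, we obtain $B_i=PA_iQ$ over $k'$. It remains to descend to $\mathbb F_q$.

First, $f$ is irreducible over $K$. Otherwise its restriction to a good section would factor, and two factors would meet in infinitely many singular points of $\mathbb P^4$.

Next, suppose $XA_i=A_iY$ for all $i$. Some $K$-linear combination of the $A_i$ is invertible, so $X$ and $Y$ are conjugate. For an eigenvalue $\lambda$, every $A_i$ maps $\ker(Y-\lambda)$ into $\ker(X-\lambda)$, and these two spaces have the same dimension. If that dimension were less than $n$, the tuple would be block triangular and $f$ would factor. Hence $X=Y$ is scalar.

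Now regard the $B_i$ as $\mathbb F_q$-linear maps on $(k')^n$. This tuple is equivalent over $\mathbb F_q$ to $(A_i\otimes I_e)_i$. By the previous paragraph, the algebra of pairs of $\mathbb F_q$-linear maps
$$\{(X,Y):XB_i=B_iY\text{ for all }i\}$$
is isomorphic to $M_e(\mathbb F_q)$. Compute it, and use (F4) to find a primitive idempotent $(X,Y)$.

The restrictions $B_i:\operatorname{im}Y\to\operatorname{im}X$ form a tuple equivalent to $(A_i)$ over $\mathbb F_q$. Its determinant is $\gamma f$ for some $\gamma\in\mathbb F_q^\times$. Find $\gamma$ by evaluating at a point where $f\ne0$, and rescale one row. This proves (b).

### Rational output

An FMAI oracle supplies $\rho$ over $\mathbb Q$. This gives one direction of (c).

For the other direction, FMAI reduces in randomized polynomial time to determinant equivalence testing [MNS20, Corollary 1.1]. So let $F(z)=\det(Tz)$, where $T:\mathbb Q^{n^2}\to M_n(\mathbb Q)$ is an unknown isomorphism. By Lemma 4, the surjective map $T$ is nondegenerate. Hence a random five-variable restriction $\varphi(y)=F(Ry)$ comes from a good section with high probability.

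Ask for any rational $n\times n$ representation $\varphi=\det B(y)$. By Lemma 6(3), $B$ is good. By Lemma 6(2), we can solve the linear systems
$$\operatorname{tr}(C_i\operatorname{adj}B(y))=(\partial_iF)(Ry)$$
for rational matrices $C_i$. Since $\widehat G$ depends only on $\varphi$,
$$F(z)=\widehat G\Big(\sum z_i(\partial_iF)(Ry)\Big)=\det\Big(\sum z_iC_i\Big).$$
The $C_i$ form a basis of $M_n(\mathbb Q)$, because the forms $(\partial_iF)(Ry)$ form a basis of $W$. This solves the equivalence problem. Inputs that are not equivalent to the determinant are rejected by checking independence of the $C_i$ and testing the identity at a random point. ∎

## 7. Proof of Theorem 2

Lemma 5 with $c=3$ gives the probability bound. Enlarge a small finite field as in Section 6, and apply Theorem 8. We obtain $W$, $\widehat G$ and the $g_i$, where $W$ is a copy of the space of symmetric matrices.

Choose $w_0$ with $\widehat G(w_0)\ne0$, and let $C_0$ be the corresponding matrix. Identify a symmetric matrix $C$ with the operator $U=C_0^{-1}C$. Then $W$ is the space of operators that are self-adjoint for $\beta(x,x')=x^TC_0x'$, and $w_0$ is the identity.

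Put $\tau(U,U')=\operatorname{tr}(UU')$ and $U\circ U'=(UU'+U'U)/2$. The formal logarithmic derivatives of $\widehat G$ at $w_0$ are
$$D_UD_{U'}\log\widehat G=-\tau(U,U'),\qquad D_UD_{U'}D_{U''}\log\widehat G=2\,\tau(U\circ U',U'').$$
They can be computed by interpolation. The form $\tau$ is nondegenerate on $W$, as one sees in a $\beta$-orthonormal basis over $K$. So we can compute the product $\circ$, and hence powers of elements of $W$.

A random $U\in W$ has $n$ distinct eigenvalues with high probability. Adjoin one of them, and compute its spectral projector $e$ as a polynomial in $U$. This projector is self-adjoint of rank one, so its image is spanned by a vector $v$ with $\beta(v,v)\neq0$. For the analysis, rescale $\beta$ by a constant $\gamma$ so that $\beta(v,v)=1$. Writing $x^*=\beta(x,\cdot)$, we have $e=vv^*$.

Compute the space
$$\mathcal Y=\{Y\in W:e\circ Y=Y/2\}=\{vw^*+wv^*:w\in v^\perp\}.$$
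For $Y=vw^*+wv^*$ we have $Y^2=ww^*+\beta(w,w)e$ and $\tau(Y^2,e)=\beta(w,w)$. Thus, with $x=\alpha v+w$,
$$xx^*=\alpha^2e+\alpha Y+Y^2-\tau(Y^2,e)\,e.$$

The right side is computable from $(\alpha,Y)$, and $(\alpha,Y)\mapsto x$ is a linear isomorphism onto the $n$-dimensional space. So we can compute the quadratic forms
$$(\alpha,Y)\longmapsto\tau(g_i,xx^*)=\gamma\,x^TA_ix.$$
Their Gram matrices, in any common basis, are $\gamma P^TA_iP$ for a single invertible $P$. ∎

Over $\mathbb Q$, suppose we know a rational point $a$ at which $\sum a_iA_i$ is positive definite. Taking $w_0=\sum a_ig_i$ makes the adjoined eigenvalue real. The algorithm then recovers the linear matrix inequality of a generic spectrahedron, in three or more affine variables, from its boundary polynomial.

## 8. What remains open

For nonsymmetric matrices with $m=4$, the general determinantal surface is smooth. Our method has no singular points to use, and efficient recovery remains open. For $m\le3$, general tuples are not determined by their determinant once $m=3$ and $n\ge3$, and the cases $m\le 2$ amount to univariate factorization.

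Theorem 1 also makes no claim about degenerate tuples, such as the highly singular ones that arise when branching programs are converted to determinants.
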